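# Typical Arnold and Kochergin flows have countable Lebesgue spectrum

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that over almost every interval exchange transformation, every special flow with asymmetric logarithmic singularities has Lebesgue spectrum of infinite multiplicity. This determines the spectrum of typical mixing locally Hamiltonian flows with non-degenerate saddles, in every genus. We prove the same for power singularities of every exponent in $(0,1)$.

## 1. Introduction

Let $T$ be an interval exchange transformation (IET) of $I=[0,1)$, with intervals $I_i=[a_{i-1},a_i)$, $1\le i\le d$. Put $\Sigma=\{a_0,\dots,a_d\}$ and $r(x)=\operatorname{dist}(x,\Sigma)$. A *roof* is an integrable function $f\in C^2(I\setminus\Sigma)$ with $\inf f>0$. Minimal components of smooth area-preserving surface flows are special flows over IETs. Two classes of roofs typically produce mixing.

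**(Log)** *Arnold flows.* On each $I_i$,
$$f''(x)=\frac{C_i^+}{(x-a_{i-1})^2}+\frac{C_i^-}{(a_i-x)^2}+O\big(r(x)^{-3/2}\big),$$
where $C_i^\pm\ge0$ and $c_*:=\sum_i(C_i^--C_i^+)\ne0$.

**(Pow)** *Kochergin flows.* For some $\gamma\in(0,1)$ we have $|f'|\le Cr^{-1-\gamma}$ and $f''\ge-C$, and $f''\ge c\,r^{-2-\gamma}$ on a one-sided neighbourhood of some point of $\Sigma$. Weaker power or logarithmic singularities may also be present.

A flow has *countable Lebesgue spectrum* if its Koopman representation on the mean-zero functions has Lebesgue spectral type and infinite multiplicity almost everywhere.

### Previous results

Mixing is due to Kochergin [Koc] for power singularities. For logarithmic ones it was conjectured by Arnold [Arn] and proved for typical bases by Sinai–Khanin [SK], Ulcigrai [Ulc] and Ravotti [Rav]. The best spectral results were these.

- Fayad, Forni and Kanigowski [FFK] proved countable Lebesgue spectrum over almost every *rotation*, for *one* symmetric power singularity with $\gamma>0.999$.
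- Frączek, Kanigowski and Ulcigrai [FKU], extending [CFKU], proved that *symmetric* logarithmic singularities ($c_*=0$) typically give singular spectrum. These flows are not mixing.

The spectral type of Arnold flows is Question 2 of [FFK]. Fayad and Krikorian [FK, Question 35] ask whether it is in general purely singular. According to [FKU], it was unknown even in genus one and in special cases. Correlations can be as large as $1/\log t$ along sequences of times [LL], whereas the method of [FFK] rests on square-integrable correlations. Weaker power singularities and general IETs are the subject of [FFK, Question 1] and [KL, Question 8].

### New results

Section 2 defines a Diophantine condition (D). It holds for Lebesgue almost every IET with any given irreducible permutation, and for every rotation of bounded type.

**Theorem A.** *If $T$ satisfies (D), then for every roof satisfying (Log) the special flow has countable Lebesgue spectrum.*

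**Theorem B.** *If $T$ satisfies (D), then for every roof satisfying (Pow) the special flow has countable Lebesgue spectrum.*

Consider locally Hamiltonian flows on a compact orientable surface that have non-degenerate fixed points and a saddle loop homologous to zero. Ravotti [Rav, §§2–3] constructs an open dense set of them whose minimal components have asymmetric logarithmic roofs. He also shows that properties of almost every IET transfer to almost every such flow, for Katok's measure class. These roofs satisfy (Log); see the expansion in [LL, §2.2]. Hence:

**Corollary C.** *In every genus $g\ge1$, almost every flow in this open dense set has countable Lebesgue spectrum on each minimal component.*

So the question of Fayad and Krikorian has a negative answer. Together with [FKU], this gives a dichotomy for typical flows with non-degenerate fixed points: symmetric singularities give singular spectrum, and asymmetric ones give countable Lebesgue spectrum.

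### Method

For Theorem A we bound the *entropy* of spectral measures, one dyadic time scale at a time. Shearing shows that the time scale $2^k$ contributes at most $1/k$, up to powers of $\log k$ (Section 4). This just fails to be summable.

The bound can be nearly attained only if twisted Birkhoff sums concentrate on peaks of nearly maximal height. In Section 5 we exclude this, using the convexity of the roof at many renormalization scales.

That step combines the Halász–Montgomery large values method [Mon] with cancellation scale by scale, in the spirit of Dolgopyat [Dol]. The use of observables on thin towers to obtain equivalence to Lebesgue measure and infinite multiplicity comes from [FU, FFK].

## 2. The Diophantine condition

Write $S_n\phi$, $n\in\mathbb Z$, for the Birkhoff cocycle of $\phi$. Whenever a large integer $N$ is given, we put
$$k=\log_2N,\qquad L=\log k,\qquad \Theta=e^{L^{1/4}}.$$

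Fix an integer $M$. An integer $q>M$ is *good* if the following hold.

**(G1)** Every orbit segment of length $q$ visits every interval of length $1/q$ at most $M$ times.

**(G2)** There is $\beta$ with $|\beta|\ge 1/(Mq)$ such that every subinterval of $I$ of length $M/q$ contains an open interval $J$ of length $|\beta|+1/(Mq)$ with these properties:

- $T^jJ\cap\Sigma=\emptyset$ for $0\le j<q$;
- $T^qx=x+\beta$ for $x\in J$;
- for $x\in J$, the set $\{T^jx\}_{0\le j<q}$ meets every subinterval of $I$ of length $M/q$.

An integer $k$ is *regular* if $[t,\Theta t]$ contains a good integer whenever $2^k/k\le t\le2^k$. Condition **(D)** consists of two requirements.

**(D1)** For all large $N$, all intervals $K\subset I$ with $N|K|\ge e^{L^3}$, all $x$, and all $0\le n\le N$,
$$\big|S_n1_K(x)-n|K|\big|\le k^{-10}N|K|.$$

**(D2)** For some $M$, we have $\sum_{k\text{ not regular}}(\log k)^9/k<\infty$.

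Note that (D1) implies ergodicity, and (D2) implies that there are infinitely many good integers.

**Proposition 2.1.** *Almost every IET, and every rotation of bounded type, satisfies (D).*

*Proof.* We use Rauzy–Veech induction [Vee]. After $n$ steps, $I$ is partitioned into $d$ towers, whose floors are intervals with interiors disjoint from $\Sigma$. The largest height $R_n$ satisfies $R_{n+1}\le2R_n$.

Fix a path $\mathsf p_1\mathsf p_2$ in the Rauzy diagram such that both $\mathsf p_i$ have positive matrices, and such that any IET whose induction starts with $\mathsf p_2$ has a first interval of relative length greater than $0.99$. It exists because Rauzy classes are strongly connected and the cylinders around almost every IET shrink to a point. Call $n$ *marked* if $\mathsf p_1$ ends and $\mathsf p_2$ begins at time $n$.

*Marked times give good integers.* At a marked time all heights are comparable to $R_n$ and all widths to $1/R_n$. Let $q$ be the height of the first tower. Then (G1) holds for a fixed large $M$.

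The first tower passes through every floor of the partition that precedes $\mathsf p_1$, so its floors are $C/q$-dense. The map $T^q$ translates its base $I'$ by some $\beta$. By irreducibility, $\beta$ is a nonempty sum of other widths, so $c/q\le\beta\le|I'|/99$. Let $J_0$ be the interior of $I'\cap(I'-\beta)$. Subintervals of the $T^jJ_0$, $0\le j<q$, then give (G2).

*Marked times are frequent.* We use two results of Kerckhoff [Ker, Corollaries 1.7 and 1.2], restated in [Ch, §2].

- Conditionally on any initial path, with probability at least $c$ the ratios of the heights become bounded by $C$ before the largest height grows by a factor $C$.
- At such a time, the conditional law of the normalized length vector is uniformly comparable to Lebesgue measure.

So, with conditional probability at least $c'$, the path $\mathsf p_1\mathsf p_2$ is traversed before the largest height grows by a factor $C'$. Iterating,
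$$\mathbb P\big(\text{no marked }n\text{ has }\log R_n\in[t,t+s]\big)\le Ce^{-cs}\qquad(s,t\ge0).$$
Thus $k$ fails to be regular with probability at most $CLe^{-cL^{1/4}}$, and (D2) holds almost surely. By Borel–Cantelli, consecutive marked times $n<n'$ eventually satisfy $R_{n'}\le R_n(\log R_n)^C$.

*Proof of (D1).* Take the first marked $n$ with $R_n\ge k^{11}/|K|$. Sandwich $1_K$ between indicators $\phi_\pm$ of unions of floors, with $\int\phi_\pm=(1+O(k^{-11}))|K|$. The averages of $\phi_\pm$ over the towers lie in $[0,C|K|]$.

Averages over later towers are convex combinations of earlier ones. During the path $\mathsf p_2$ following a marked time, all weights in these combinations are at least $c$, so the oscillation of the averages contracts by $1-c$. After $O(L)$ marked times, all averages equal $(1+O(k^{-11}))|K|$. The heights are then at most $e^{CL^2}/|K|\le k^{-11}N$. An orbit segment consists of complete passages through these towers and at most two incomplete ones. This gives (D1).

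*Bounded type.* For a rotation by $\alpha$ of bounded type, the Denjoy–Koksma inequality bounds the left side of (D1) by $O(k)$. Every large denominator $q=q_m$ is good, with $\beta=q_m\alpha-p_m$. Indeed, the gaps between the points $-j\alpha$, $0\le j<q$, have lengths between $\|q_{m-1}\alpha\|\ge|\beta|+\|q_{m+1}\alpha\|$ and $2/q$, and only one gap contains $-q\alpha$. So all large $k$ are regular. ∎

From now on $T$ satisfies (D). We rescale time so that $\int f=1$, and ignore the countably many orbits that meet $\Sigma$. We write
$$x_n=T^nx,\qquad t_n=S_nf(x).$$

## 3. Spectral measures and test functions

The numbers $t_n$ are $(\inf f)$-separated. Hence, for every bounded interval $\Lambda$,
$$\int_\Lambda\Big|\sum_n\alpha_ne^{i\lambda t_n}\Big|^2d\lambda\le C\sum_n|\alpha_n|^2,\tag{3.1}$$
where $C$ depends only on $|\Lambda|$ and $\inf f$. To see this, majorize $1_\Lambda$ by a function with compactly supported Fourier transform.

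Define unitary operators on $L^2(I)$ by $V_\lambda u=e^{i\lambda f}\,u\circ T$. For $u\in L^2(I)$ put $c_n(\lambda)=\langle V_\lambda^nu,u\rangle$ and
$$\sigma^{(N)}(\lambda)=\frac1N\Big\|\sum_{0\le n<N}V_\lambda^nu\Big\|^2=\sum_n\Big(1-\frac{|n|}N\Big)_+c_n(\lambda).$$
These functions converge as distributions to $\sigma=\sigma_u=\sum_nc_n$. By (3.1), $\sigma_u$ is a positive measure giving mass at most $C\|u\|^2$ to each unit interval.

Let $\varphi\in C_c^\infty(0,\inf f)$ and $\hat\varphi(\lambda)=\int\varphi(s)e^{i\lambda s}ds$. The autocorrelation at time $t$ of the observable $u(x)\varphi(s)$ is
$$\sum_n\iint u(x_n)\overline{u(x)}\,\varphi(s+t-t_n)\overline{\varphi(s)}\,ds\,dx=\frac1{2\pi}\int e^{-i\lambda t}|\hat\varphi|^2\,d\sigma_u.\tag{3.2}$$

Let $Q$ be $1$ or a good integer. Let $\mathcal U_A(Q)$ be the set of $u\in C^1_c(0,1)$ with $\|u\|_2=1$ that are supported in an interval $J_u$ of length at most $1/Q$ and satisfy
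$$|u|\le AQ^{1/2},\qquad|u'|\le AQ^{3/2},\qquad T^nJ_u\cap J_u=\emptyset\quad(0<|n|<Q/A).$$
Let $u^*$ be $Q^{1/2}$ times the indicator of the $1/Q$-neighbourhood of $J_u$. By (G1), for every interval of integers $P$,
$$\sum_{n\in P}u^*(x_n)^2\le C(|P|+Q).\tag{3.3}$$

**Lemma 3.1.** *Suppose that for every $A$:*

1. *$\sigma_u$ is absolutely continuous on $\mathbb R\setminus\{0\}$ for all $Q$ and all $u\in\mathcal U_A(Q)$;*
2. *if $u_j\in\mathcal U_A(Q_j)$ and $Q_j\to\infty$, the densities of $\sigma_{u_j}$ tend to $1$ in $L^1_{\rm loc}(\mathbb R\setminus\{0\})$.*

*Then the flow has countable Lebesgue spectrum.*

*Proof.* Every unit vector $u\in C_c^1(0,1)$ lies in some $\mathcal U_A(1)$. The flow translates of the observables $u(x)\varphi(s)$ span a dense subspace. By (3.2) and ergodicity, the spectrum on mean-zero functions is absolutely continuous.

Let $Q$ be good, take $J$ from (G2), and let $J'$ be the concentric interval of length $1/(2M^2Q)$. Then $T^nJ'\cap J'=\emptyset$ for $0<n<Q/M$. Otherwise $T^n$ would translate $J$ by at most $|J'|$, and the centre of $J$ with its first $M$ images under $T^n$ would contradict (G1).

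Rescale $p$ fixed orthonormal functions in $C^1_c(0,1)$ to $J'$. All unit vectors in their span lie in $\mathcal U_A(Q)$, with $A$ independent of $Q$. By hypothesis 2 and polarization, their matrix of cross-densities tends to the identity in $L^1_{\rm loc}(\mathbb R\setminus\{0\})$ as $Q\to\infty$.

Up to the factor $|\hat\varphi|^2/2\pi$, which is nonzero almost everywhere, this is the Gram matrix of $p$ vectors in the spectral fibre at $\lambda$. So the multiplicity is at least $p$ at Lebesgue almost every $\lambda$. ∎

**Conventions.** Below, $u\in\mathcal U_A(Q)$ and $\Lambda$ is an arbitrary compact interval in $\mathbb R\setminus\{0\}$. Constants may depend on $T,f,A,\Lambda$, but not on $u$, $Q$ or $N$. Since each estimate holds for every $\Lambda$, we freely use earlier estimates on slightly larger intervals.

## 4. The shearing estimate

In Sections 4–6 we assume (Log).

### 4.1 Birkhoff sums

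For large $N$ put
$$\kappa=c_*\log N,\qquad r_0=\frac{e^{L^3}}N,\qquad z_N=\Big(\frac1r-\frac1{2r_0}\Big)_+.$$

**Lemma 4.1.** *Let $|n|\le N$.*

*(a) $|S_nf'(x)-\kappa n|\le C\big(NL^3+|S_nz_N(x)|\big)$.*

*(b) If $r(x_j)>N^{-2}$ for all $|j|\le N$, then $|t_n-n|\le CNk^{-9}$.*

*Proof.* We may take $n\ge0$.

(a) On $\{r\le r_0\}$ we have $|f'|\le Cz_N$. For $s\ge r_0$, (D1) counts the visits to a one-sided $s$-neighbourhood of a point of $\Sigma$ with error at most $k^{-10}Ns$. Integrating by parts and using $|f''|\le Cr^{-2}$ gives
$$S_n(f'1_{r>r_0})=n\int_{r>r_0}f'+O(Nk^{-9}).$$
The integral equals $c_*\log(1/r_0)+O(1)=\kappa+O(L^3)$.

(b) By (D1), visits to any interval are counted with error $O(k^{-10}N)$. Apply Koksma's inequality to $f1_{r>N^{-2}}$, which has variation $O(k)$ and integral $1+O(k/N^2)$. ∎

### 4.2 Dyadic pieces of the spectral measure

Let $D=-i\,d/d\lambda$. For $\theta\in C_c^\infty(\mathbb R)$ and $N>0$,
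$$\theta(D/N)\sigma(\lambda)=\sum_n\int\theta(t_n/N)\,e^{i\lambda t_n}u(x_n)\overline{u(x)}\,dx.$$
Put $c_0=\inf f/(2A)$.

**Lemma 4.2.** *For large integers $N\ge c_0Q$,*
$$\Big\|\sum_n\theta(n/N)c_n-\theta(D/N)\sigma\Big\|_{L^1(\Lambda)}\le C_\theta k^{-2}.$$

*Proof.* By invariance of Lebesgue measure, the difference equals
$$\frac1N\int\sum_{0\le m<N}\sum_{|n|\le CN}\Big[\theta\Big(\frac{n-m}N\Big)-\theta\Big(\frac{t_n-t_m}N\Big)\Big]e^{i\lambda(t_n-t_m)}u(x_n)\overline{u(x_m)}\,dx.$$
Write $\theta(t)=\int\tilde\theta(\tau)e^{i\tau t}d\tau$. For fixed $x$ and $\tau$, the double sum becomes a difference of two products of exponential sums. By (3.1), (3.3) and Cauchy–Schwarz, its $L^1(\Lambda)$ norm is at most
$$CN(1+|\tau|)\min\Big(1,\max_{|n|\le CN}\frac{|t_n-n|}N\Big).$$
By Lemma 4.1(b), the minimum is $O(k^{-9})$ outside a set of $x$ of measure $O(1/N)$. ∎

Fix a smooth even function $g$ that is positive on $(-1,1)$ and zero elsewhere. Define
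$$W(x,\lambda)=\frac1{\sqrt N}\sum_ng\Big(\frac nN\Big)V_\lambda^nu(x),\qquad W_1(x,\lambda)=\frac1{\sqrt N}\sum_n\frac nN\,g\Big(\frac nN\Big)V_\lambda^nu(x),$$
and $\rho_N(\lambda)=\|W(\cdot,\lambda)\|^2$. Put
$$\psi(t)=\int sg(s)g(s-t)\,ds=\tfrac t2(g*g)(t).$$
This function is odd, and it is nonzero for $0<|t|<2$. With $P_y$ the Poisson kernel of the upper half-plane, set
$$F_N=\psi(D/N)\sigma,\qquad U_y=1+P_y*\sigma,\qquad\varepsilon_N=\int_\Lambda\frac{|F_N|^2}{U_{1/N}}\,d\lambda.$$

Our goal is to show that $\sum_k\varepsilon_{2^k}$ converges.

The function $F_N$ is purely imaginary. It vanishes for $N\le c_0Q$, by the definition of $\mathcal U_A(Q)$. Schwartz kernels are dominated by the Poisson kernel, so $|\theta(D/N)\sigma|\le C_\theta U_{1/N}$. In particular,
$$|F_N|\le CU_{1/N},\qquad\varepsilon_N\le C\qquad(N>0).\tag{4.1}$$

By Poisson summation, the coefficients of $c_n$ in $\rho_N$ and in $\langle W_1,W\rangle$ are $(g*g)(n/N)$ and $\psi(n/N)$, up to $O(N^{-2})$. Lemma 4.2 therefore gives, for $N\ge c_0Q$,
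$$\rho_N\le CU_{1/N}+e_0,\qquad|F_N|\le|\operatorname{Im}\langle W_1,W\rangle|+e_0,\qquad\int_\Lambda e_0\le Ck^{-2}.\tag{4.2}$$

**Proposition 4.3.** *For large $N\ge c_0Q$ there is a set $B\subset I$, with $|B|\le CL^9/k$, such that the function $b(\lambda)=\int_B(|W|^2+|W_1|^2)\,dx$ satisfies*
$$\varepsilon_N\le C\int_\Lambda\min\Big(\frac{b^2}{U_{1/N}},U_{1/N}\Big)d\lambda+\frac C{kL^3}.\tag{4.3}$$
*Consequently, for all large $N$,*
$$\varepsilon_N\le CL^9/k.\tag{4.4}$$

*Proof.* Put $Z(x)=\sum_{|j|\le N}z_N(x_j)$ and $H=Nk/L^6$. Let
$$B=\{Z>H\},\qquad\chi=\min\big(1,(2-Z/H)_+\big).$$
We have $\int\min(Z,2H)\le(2N+1)\int\min(z_N,2H)\le CNL^3$. Hence
$$|B|\le CL^9/k,\qquad\int\chi^2Z^2\le CN^2k/L^3.$$

Since $|z_N'|\le2z_N^2+r_0^{-2}1_{r<2r_0}$, (D1) gives $|Z'|\le2Z^2+CN^2$. Thus $\chi$ is Lipschitz and $|\chi'|\le CH1_B$. Also, $\chi$ vanishes near $0$, near $1$, and near every point where some $T^n$ or $S_nf$ with $|n|\le N$ is not smooth.

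Let $E=\partial_xW-i\lambda\kappa NW_1$. Explicitly,
$$E=\frac1{\sqrt N}\sum_ng(n/N)\,e^{i\lambda t_n}\big[i\lambda(S_nf'-\kappa n)u(x_n)+u'(x_n)\big].$$
By Lemma 4.1(a), (3.1) and (3.3), we have $\int_\Lambda|E|^2d\lambda\le C(NL^3+Z)^2$. So the function $e_1(\lambda)=\|\chi E\|^2/(kN)^2$ satisfies $\int_\Lambda e_1\le C/(kL^3)$.

Integrating the derivative of $\chi|W|^2$ over $I$ gives
$$2\lambda\kappa N\int\chi\operatorname{Im}(W_1\overline W)\,dx=\int\chi'|W|^2dx+2\operatorname{Re}\int\chi E\overline W\,dx.$$
Therefore $|\operatorname{Im}\langle W_1,W\rangle|\le C(b+\sqrt{\rho_Ne_1})$. Write $U=U_{1/N}$. By (4.2),
$$|F_N|\le C\big(b+\sqrt{Ue_1}+e_0+e_1\big).$$
Together with (4.1), this gives $|F_N|^2/U\le C\big(\min(b^2/U,U)+e_0+e_1\big)$, which proves (4.3).

Finally, $\min(b^2/U,U)\le b$, and $\int_\Lambda b\le C|B|$ by (3.1) and (3.3). This proves (4.4). ∎

### 4.3 Passing to the Poisson extension

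With $\nabla$ the gradient in $(\lambda,y)$, define
$$\mathcal I(y)=\int_\Lambda\frac{y^2|\nabla U_y|^2}{U_y}\,d\lambda.$$

**Lemma 4.4.** *With $\varepsilon_N$ computed on a slightly larger interval,*
$$\mathcal I(y)\le C\sum_{N\in2^{\mathbb Z}}\min\Big(yN,\frac1{yN}\Big)^{1/2}\big(\varepsilon_N+\min(1,1/N)\big).$$

*Proof.* The components of $y\nabla U_y$ are $m(yD)\sigma$, where $m(t)=ite^{-|t|}$ or $m(t)=-|t|e^{-|t|}$. Choose a smooth $\vartheta$, supported in $1/4\le|t|\le1$, with $\sum_{N\in2^{\mathbb Z}}\vartheta(t/N)=1$ for $t\ne0$.

Put $s=yN$ and $\phi_s(t)=\vartheta(t)m(st)/\psi(t)$. Then $m(yD)\sigma=\sum_N\phi_s(D/N)F_N$. Since $\|\phi_s\|_{C^2}\le C\min(s,1/s)$,
$$y|\nabla U_y|\le C\sum_N\min(s,1/s)\,P_{1/N}*|F_N|.$$

By Cauchy–Schwarz,
$$(P_{1/N}*|F_N|)^2\le U_{2/N}\cdot P_{1/N}*\big(|F_N|^2/U_{1/N}\big).$$
Also $U_{2/N}\le2\max(s,1/s)U_y$. Applying Cauchy–Schwarz to the sum over $N$, we get
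$$\frac{y^2|\nabla U_y|^2}{U_y}\le C\sum_N\min(s,1/s)^{1/2}\,P_{1/N}*\frac{|F_N|^2}{U_{1/N}}.$$

Integrate over $\Lambda$. By (4.1), $|F_N|^2/U_{1/N}$ has bounded integral over every unit interval. So its part outside the larger interval contributes $O(\min(1,1/N))$. ∎

## 5. Twisted Birkhoff sums do not concentrate

In this section $k$ is large and regular, and $N=2^k\ge kQ$. Set
$$\eta=L^{-50},\qquad\ell=\lceil Nk^{-1/2}\rceil,\qquad\delta_0=\frac{k^{0.2}}N,\qquad\delta_1=\frac{k^{0.4}}N,\qquad h=\frac\eta{k\ell},\qquad y_1=k\delta_0.$$

**Proposition 5.1.** *For every $x$,*
$$\int_\Lambda\big(|W(x,\lambda)|^2-C\eta k\,U_{y_1}(\lambda)\big)_+\,d\lambda\le C\eta.$$
*The same holds for $W_1$.*

Fix $x$. We treat both cases at once by writing $W=N^{-1/2}\sum_nw_ne^{i\lambda t_n}u(x_n)$. The $w_n$ are real and bounded, vanish for $|n|\ge N$, and satisfy $|w_{n+1}-w_n|\le C/N$.

By regularity and (G1), if $N/k\le n\le N$, then an orbit segment of length $O(n)$ satisfies
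$$\#\{\text{visits to an interval }K\}\le C(1+\Theta n|K|).\tag{5.1}$$

### Step 1. A change of frequency acts as a translation

Put $p_j=g(j/\ell)/\sum_ig(i/\ell)$ and $Y_\lambda=\sum_jp_jV_\lambda^ju$. Then $\|Y_\lambda\|^2\le C\rho_\ell(\lambda)/\ell$. Let
$$\mathcal G=\{|m|\le N:\ r(x_{m+j})>\delta_1\text{ for all }|j|\le\ell\}.$$
By (5.1), the other indices in $[-N,N]$ are covered by $C\Theta k^{0.4}$ intervals of length $2\ell+1$. Their total length is $O(\Theta k^{-0.1}N)$.

For $0\le\delta\le\delta_0$, put $\lambda_\delta=\lambda(1+\kappa\delta)$ and
$$v_\delta=\frac1{h\sqrt N}\sum_{m\in\mathcal G}w_m\,e^{-i\lambda_\delta t_m}\,1_{[x_m+\delta,\;x_m+\delta+h]}\in L^2(I).$$
We claim that
$$\int_\Lambda\big|W(x,\lambda_\delta)-\langle Y_\lambda,v_\delta\rangle\big|^2d\lambda\le C\eta^2.\tag{5.2}$$

Let $m\in\mathcal G$, $|j|\le\ell$ and $0\le s\le2\delta_0$. Then $T^j(x_m+s)=x_{m+j}+s$. Summing (5.1) over dyadic distances to $\Sigma$ gives
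$$|S_jz_\ell(x_m+s)|\le C(1/\delta_1+\Theta\ell L^3)\le C\ell k^{0.1}.$$
Lemma 4.1 at scale $\ell$ now yields
$$S_jf'(x_m+s)=\kappa j+O(\ell k^{0.1}),\qquad S_jf(x_m)=j+O(\ell k^{-9}).$$
Hence, for $s\in[\delta,\delta+h]$,
$$S_jf(x_m+s)=(1+\kappa\delta)S_jf(x_m)+\tau_m,\qquad|\tau_m|\le C(k\ell h+k^{-0.2})\le C\eta.$$
Here $\tau_m$ depends on $j,s,\delta$, but not on $\lambda$.

It follows that $\langle Y_\lambda,v_\delta\rangle$ is the average, over $j$ with weights $p_j$ and over $s\in[\delta,\delta+h]$, of
$$\frac1{\sqrt N}\sum_{m\in\mathcal G}w_m\,e^{i\lambda_\delta t_{m+j}}\,e^{i\lambda\tau_m}\,u(x_{m+j}+s).$$
For fixed $j$ and $s$ we turn this sum into $W(x,\lambda_\delta)$ by four changes. Their costs in $L^2(\Lambda)$ are bounded by (3.1) and (3.3).

- Removing $e^{i\lambda\tau_m}$ costs $O(\eta)$, as one sees by expanding it in a power series.
- Replacing $u(x_{m+j}+s)$ by $u(x_{m+j})$ costs $O(Q\delta_0)$.
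- Replacing $w_m$ by $w_{m+j}$ costs $O(\ell/N)$.
- Restoring the missing indices costs $O((\Theta k^{-0.1})^{1/2})$, since $\ell\ge Q$.

Each cost is $O(\eta)$, which proves (5.2).

Now fix $\lambda\in\Lambda$. With $\Psi(t)=(1-|t|)_+$, the normalized Gram kernel is
$$\Gamma(\delta,\delta'):=h\langle v_{\delta'},v_\delta\rangle=\frac1N\sum_{m,n\in\mathcal G}w_mw_n\,\Xi(m,n),$$
where
$$\Xi(m,n)=e^{i(\lambda_\delta t_m-\lambda_{\delta'}t_n)}\,\Psi\Big(\frac{x_m-x_n+\delta-\delta'}h\Big).$$
Since $\Theta Nh\le1$, (5.1) shows that any interval of length $O(h)$ contains $O(1)$ of the points $x_m$, $|m|\le2N$. So only $O(N)$ pairs in this range have $\Xi\ne0$, and $|\Gamma|\le C$.

In Steps 2 and 3 we prove that, for each $\delta$,
$$\big|\{\delta'\in[0,\delta_0]:|\Gamma(\delta,\delta')|>\eta^3\}\big|\le\eta^5\delta_0/k.\tag{5.3}$$

### Step 2. Cancellation at one good scale

Let $q\in[Nk^{-0.1},N]$ be good. Divide $I$ into equal intervals of length between $5M/q$ and $10M/q$. In the middle fifth of each, choose $J$ as in (G2), and let $J^0$ be the middle third of $J\cap(J-\beta)$. The intervals $J^0+j\beta$, for $j=0,1,2$ and all chosen $J$, are pairwise disjoint. Moreover $T^{jq}$ is the translation by $j\beta$ on $J^0$.

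Let $\xi$ lie in the convex hull of $J^0\cup(J^0+\beta)$. Its first $q$ iterates stay at distance at least $1/(3Mq)$ from $\Sigma$. We claim that
$$S_qf'(\xi)=\kappa q+O(qL^3),\qquad cq^2\le S_qf''(\xi)\le Cq^2.\tag{5.4}$$
The first estimate follows from Lemma 4.1(a), since (G1) gives $S_qz_q(\xi)\le CqL^3$. For the second, (G1) gives $S_q(r^{-2})\le Cq^2$ and $S_q(r^{-3/2})\le Cq^{3/2}$. The main terms in (Log) are nonnegative, and by (G2) some iterate lies within $M/q$ of a singularity, on a side with positive coefficient.

On each square $J^0\times J'^0$ define, for $j=0,1,2$,
$$\omega_j(\xi,\xi')=\exp i\big(\lambda_\delta S_{jq}f(\xi)-\lambda_{\delta'}S_{jq}f(\xi')\big).$$
Choose a $Cq$-Lipschitz function $0\le\pi\le1$ on the square that vanishes on its boundary and equals $1$ on the concentric square of half the side. Put
$$\mathcal M_q(\xi+j\beta,\xi'+j\beta)=1-\pi+\pi\,\overline{\omega_j}\,\frac{\omega_0+\omega_1+\omega_2}3\qquad(j=0,1,2),$$
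where the right side is evaluated at $(\xi,\xi')$. Put $\mathcal M_q=1$ elsewhere. This function has three properties.

**(M1)** *We have $|\mathcal M_q|\le1$ and $|\mathcal M_q(\xi+s,\xi'+s)-\mathcal M_q(\xi,\xi')|\le CqL^3|s|$.*

Indeed, $S_{2q}f(\xi)=S_qf(\xi)+S_qf(\xi+\beta)$. In the diagonal derivative of the phase of $\omega_j$, the main terms in (5.4) cancel up to $O(k^2\delta_0q)=O(q)$.

**(M2)** *Every square of side $C/q$ in $I^2$ contains a square of side $c/q$, independent of $\delta$ and $\delta'$, on which $|\mathcal M_q|\le1-c$.*

Put $\phi(\xi)=S_qf(\xi+\beta)-S_qf(\xi)$. By (5.4), $|\phi|\le Ck$ and $cq\le|\phi'|\le Cq$ on each $J^0$. Thus
$$\omega_0\omega_2\overline{\omega_1}^{\,2}=e^{i\lambda(\phi(\xi)-\phi(\xi'))}+O(k^2\delta_0).$$
Since $\lambda$ is bounded away from $0$ and $\infty$, each half-size square contains a square of side $c/q$ on which this quantity stays at distance at least $c$ from $1$. There $|\omega_0+\omega_1+\omega_2|\le3-c$.

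**(M3)** *The pairs $(m,n)\in\mathbb Z^2$ with $\mathcal M_q(x_m,x_n)\ne1$ lie in disjoint triples $\{(m+jq,n+jq)\}_{j=0,1,2}$ with $(x_m,x_n)\in J^0\times J'^0$. The sum of $\Xi\cdot(\mathcal M_q-1)$ over each triple is zero.*

Indeed, $x_m-x_n$ is constant along a triple, so $\Xi(m+jq,n+jq)=\omega_j\,\Xi(m,n)$. The identity then follows from the definition of $\mathcal M_q$.

### Step 3. Multiplying the gains

By regularity, choose good integers $q_1<\dots<q_\nu$ in $[Nk^{-0.1},Ne^{-\sqrt L}]$ with
$$q_{i+1}\ge e^{\sqrt L}q_i,\qquad c\sqrt L\le\nu\le\sqrt L.$$

In the sum defining $\Gamma$, drop the restriction $m,n\in\mathcal G$. This costs $O(\Theta k^{-0.1})$. Then insert the factors $\mathcal M_{q_1}(x_m,x_n),\dots,\mathcal M_{q_\nu}(x_m,x_n)$, in this order.

By (M1), the weight $w_mw_n\prod_{i'<i}\mathcal M_{q_{i'}}(x_m,x_n)$ varies by $O(L^3e^{-\sqrt L})$ along each triple of scale $q_i$. By (M3), inserting $\mathcal M_{q_i}$ therefore changes the normalized sum by $O(L^3e^{-\sqrt L})$. All these errors add up to less than $\eta^3/2$.

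By (M2) there are sets $\mathcal A_i\subset I^2$, independent of $\delta$ and $\delta'$, with these properties:

- $|\mathcal M_{q_i}|\le1-c$ on $\mathcal A_i$;
- $\mathcal A_i$ is a union of dyadic squares of a common side comparable to $1/q_i$;
- $\mathcal A_i$ fills a proportion at least $c$ of every dyadic square of side at least $C/q_i$.

Put $\Pi=\prod_i(1-c1_{\mathcal A_i})$. We have shown that
$$|\Gamma(\delta,\delta')|\le\frac{\eta^3}2+\frac CN\sum_{\substack{|m|,|n|\le N\\|x_m-x_n+\delta-\delta'|\le h}}\Pi(x_m,x_n).\tag{5.5}$$

Integrating out the scales, starting with the finest, shows that $\Pi$ has mean at most $e^{-c\nu}$ on every dyadic square of side at least $\delta_0$. Also, $\Pi$ is constant on dyadic squares of side $1/N$. By (5.1), each of these contains $O(\Theta^2)$ of the points $(x_m,x_n)$. Covering a neighbourhood of the diagonal by dyadic squares of side comparable to $\delta_0$ gives
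$$\sum_{\substack{|m|,|n|\le N\\|x_m-x_n|\le2\delta_0}}\Pi(x_m,x_n)\le C\Theta^2N^2\delta_0\,e^{-c\nu}.$$

Fix $\delta$, and cover the range of $\delta'$ by consecutive windows of length $h$. Each pair $(m,n)$ enters (5.5) for $O(1)$ windows. So the number of windows in which $|\Gamma|$ exceeds $\eta^3$ somewhere is at most
$$C\eta^{-3}\Theta^2N\delta_0\,e^{-c\nu}.\tag{5.6}$$

It remains to estimate $\Gamma$ inside one window. Write
$$\Gamma(\delta,\delta')=\frac1N\sum_ne^{-i\lambda\kappa t_n\delta'}\alpha_n(\delta').$$
On the tripled window, $\alpha_n$ is a sum of $O(1)$ bounded multiples of translates of $\Psi(\cdot/h)$. Multiply $\alpha_n\overline{\alpha_{n'}}$ by a smooth bump that equals $1$ on the window and is supported in its triple. The product has $L^1$ norm $O(h)$, and its derivative has total variation $O(1/h)$. So its Fourier transform at $\tau$ is $O(\min(h,h^{-1}\tau^{-2}))$.

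Since $|\lambda\kappa(t_n-t_{n'})|\ge ck|n-n'|$,
$$\int_{\rm window}|\Gamma|^2d\delta'\le\frac C{N^2}\sum_{|n|,|n'|\le N}\min\Big(h,\frac1{hk^2|n-n'|^2}\Big)\le\frac C{kN}.$$
By Chebyshev's inequality and (5.6), the set in (5.3) has measure at most $C\eta^{-9}\Theta^2e^{-c\nu}\delta_0/k$. As $\nu\ge c\sqrt L$, $\Theta=e^{L^{1/4}}$ and $\eta=L^{-50}$, this proves (5.3).

### Step 4. Large values

Let
$$\mathcal E=\{\delta\in[0,\delta_0]:|\langle Y_\lambda,v_\delta\rangle|^2>\eta k\rho_\ell(\lambda)\}.$$
Recall that $\|Y_\lambda\|^2/h\le Ck\rho_\ell/\eta$. Multiply each $v_\delta$ by a unimodular number that makes its inner product with $Y_\lambda$ nonnegative. Cauchy–Schwarz and (5.3) then give
$$\eta k\rho_\ell|\mathcal E|^2\le\frac{\|Y_\lambda\|^2}h\iint_{\mathcal E^2}|\Gamma|\le\frac{Ck\rho_\ell}\eta\Big(\eta^3|\mathcal E|^2+\frac{\eta^5\delta_0}k|\mathcal E|\Big).$$
Thus $|\mathcal E|\le C\eta^3\delta_0/k$. Since always $|\langle Y_\lambda,v_\delta\rangle|^2\le Ck\rho_\ell/\eta$, we obtain
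$$\frac1{\delta_0}\int_{\mathcal E}|\langle Y_\lambda,v_\delta\rangle|^2d\delta\le C\eta^2\rho_\ell(\lambda).$$

Integrate in $\lambda$, and use (5.2) and the first bound of (4.2) at scale $\ell$. This gives
$$\frac1{\delta_0}\int_0^{\delta_0}\!\!\int_\Lambda\big(|W(x,\lambda_\delta)|^2-C\eta kU_{1/\ell}(\lambda)\big)_+\,d\lambda\,d\delta\le C\eta.$$

Substitute $\mu=\lambda_\delta$. As $\delta$ varies, $\mu/(1+\kappa\delta)$ sweeps out, at nearly constant speed, an interval with endpoint $\mu$ and length comparable to $y_1$. Since $1/\ell\le y_1$,
$$\frac1{\delta_0}\int_0^{\delta_0}U_{1/\ell}\Big(\frac\mu{1+\kappa\delta}\Big)d\delta\le C\,(P_{y_1}*U_{1/\ell})(\mu)\le CU_{y_1}(\mu).$$
Convexity of $t\mapsto t_+$ now proves Proposition 5.1. ∎

## 6. Proof of Theorem A

### 6.1 The dyadic pieces are summable

Let $k$ be large and regular, and let $N=2^k\ge kQ$. We show that
$$\varepsilon_N\le C/(kL^3).\tag{6.1}$$

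Write $U=U_{1/N}$. Integrating Proposition 5.1 over $B$ gives
$$b\le C\eta L^9U_{y_1}+e_2,\qquad\int_\Lambda e_2\le C\eta L^9/k.$$
We split the integral in (4.3) into two parts.

Where $U\ge\sqrt\eta\,U_{y_1}$, either $b\le2e_2$ or $b\le C\sqrt\eta L^9U$. There
$$\min(b^2/U,U)\le2e_2+C\sqrt\eta L^9b.$$
This part contributes at most $C\sqrt\eta L^{18}/k$.

Elsewhere, $U\le4\sqrt\eta\,(\sqrt{U_{y_1}}-\sqrt U)^2$. By (4.4) and Lemma 4.4, $\mathcal I(y)\le CL^9/k$ for $1/N\le y\le y_1$. So, by Cauchy–Schwarz,
$$\int_\Lambda\big(\sqrt{U_{y_1}}-\sqrt U\big)^2\le\log(Ny_1)\int_{1/N}^{y_1}\mathcal I(y)\frac{dy}y\le\frac{CL^{11}}k.$$
Since $\sqrt\eta=L^{-25}$, this proves (6.1).

Now consider the remaining $k$. If $2^k\le c_0Q$, then $\varepsilon_{2^k}=0$. The non-regular $k$ are handled by (4.4) and (D2). By (4.4), the values $k\ge k_0$ with $c_0Q\le2^k\le kQ$ contribute at most $C(\log k_0)^{10}/k_0$ in total.

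So $\sum_{k\ge k_0}\varepsilon_{2^k}\to0$ as $k_0\to\infty$, uniformly in $Q$ and $u$. By Lemma 4.4 and (4.1),
$$\sup_Q\ \sup_{u\in\mathcal U_A(Q)}\int_0^{y_0}\mathcal I(y)\frac{dy}y\longrightarrow0\qquad(y_0\to0).\tag{6.2}$$

### 6.2 The entropy bound

Let $\zeta\ge0$ be smooth and supported in $\Lambda$. Put
$$\Phi(s)=s\log(s/2)-s+2\ge0,\qquad\mathcal H(y)=\int\zeta\,\Phi(U_y)\,d\lambda.$$
Since $U$ is harmonic, $\Delta\Phi(U)=|\nabla U|^2/U$. Therefore
$$\mathcal H''(y)=\int\zeta\,\frac{|\nabla U_y|^2}{U_y}\,d\lambda-\int\zeta''\,\Phi(U_y)\,d\lambda.$$
Taylor's formula at $y=1$ gives
$$\sup_{0<y<1}\mathcal H(y)\le\mathcal H(1)+|\mathcal H'(1)|+C\int_0^1\mathcal I(t)\frac{dt}t+C\int_0^1t\int_\Lambda\Phi(U_t)\,d\lambda\,dt.\tag{6.3}$$

For $t\le1$ we have $U_t\le C/t$ and $\int_\Lambda U_t\le C$. Hence $\int_\Lambda\Phi(U_t)\le C\log(2/t)$. With (6.2), this shows that the right side of (6.3) is finite. So the functions $U_y$ are uniformly integrable on compact subsets of $\mathbb R\setminus\{0\}$, and $\sigma_u$ is absolutely continuous there. This is hypothesis 1 of Lemma 3.1.

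Now let $u\in\mathcal U_A(Q)$ with $Q\to\infty$. Then
$$|U_y-2|\le\sum_{|n|\ge Q/A}e^{-y|n|\inf f}.$$
So $U\to2$ and $\nabla U\to0$, locally uniformly in the upper half-plane. By (6.2) and dominated convergence, the right side of (6.3) tends to $0$. By Fatou's lemma,
$$\int\zeta\,\Phi\Big(1+\frac{d\sigma_u}{d\lambda}\Big)d\lambda\to0.$$
Since $\Phi(s)\ge c\min(|s-2|,|s-2|^2)$, the densities tend to $1$ in $L^1_{\rm loc}(\mathbb R\setminus\{0\})$. This is hypothesis 2, and Theorem A follows. ∎

## 7. Proof of Theorem B

Assume (Pow). By (D1), an orbit segment of length $n$ meets every interval of a certain length $n^{-1+o(1)}$. It also visits each interval $K$ at most $n^{o(1)}(1+n|K|)$ times. Hence, uniformly in $x$,
$$S_nf''(x)\ge n^{2+\gamma-o(1)}.\tag{7.1}$$
Likewise, if $s\le1/n$ and $r(x_j)\ge s$ for $0\le j<n$, then
$$S_n|f'|(x)\le n^{o(1)}s^{-1-\gamma}.\tag{7.2}$$

We show that for $N=2^k$, uniformly in $Q$ and $u\in\mathcal U_A(Q)$,
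$$\|\sigma^{(2N)}-\sigma^{(N)}\|_{L^1(\Lambda)}\le CN^{-c}.\tag{7.3}$$
Since $\sigma^{(N)}=1$ for $N\le Q/A$, this implies both hypotheses of Lemma 3.1.

We may assume that $N$ is large and $2N>Q/A$. Let $R$ be a power of $2$ comparable to $N^{\gamma/20}$, and put $\ell=N/R$.

**Case $\ell<Q$.** We use the bound
$$|\sigma^{(2N)}-\sigma^{(N)}|\le2\sum_{Q/A\le n<2N}|c_n|.$$
By (G1), the points of $T^{-j}\Sigma$, $0\le j<2N$, cut $J_u$ into $O(R)$ intervals. Each of them meets $T^{-n}J_u$ for $O(R)$ values of $n<2N$.

So the sum involves $O(R^2)$ oscillatory integrals. Their amplitudes have supremum and variation $O(Q)$. By (7.1), their phases have second derivative at least $Q^{2+\gamma-o(1)}$. Van der Corput's lemma bounds the sum by $CR^2Q^{-\gamma/2+o(1)}$. Since $Q>N/R$, this proves (7.3).

**Case $\ell\ge Q$.** Put $X_j=\big(\sum_{0\le n<\ell}V_\lambda^nu\big)\circ T^{j\ell}$. Then
$$\sigma^{(2N)}-\sigma^{(N)}=\frac1N\operatorname{Re}\Big\langle\sum_{R\le p<2R}e^{i\lambda S_{p\ell}f}X_p,\ \sum_{0\le j<R}e^{i\lambda S_{j\ell}f}X_j\Big\rangle.\tag{7.4}$$

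Let $\tau=\gamma/10$ and
$$G_j=\{x:\ r(x_{j\ell+n})\ge(\ell R^\tau)^{-1}\text{ for }0\le n<\ell\}.$$
Then $|I\setminus G_j|\le CR^{-\tau}$. Replace every $X_j$ by $1_{G_j}X_j$, and discard the terms with $R\le p<R+R^{1-\tau}$.

By (3.1) and (3.3), each of the two sums in (7.4) has norm $O(\sqrt N)$ in $L^2(I\times\Lambda)$, and each changes by $O(\sqrt{NR^{-\tau}})$. So (7.4) changes by $O(R^{-\tau/2})$ in $L^1(\Lambda)$.

Fix a remaining pair $(p,j)$. Put $\phi=S_{p\ell}f-S_{j\ell}f$ and $\mathcal X=X_p\overline{X_j}$. Up to finitely many points, $G_p\cap G_j$ is a union of $O(N)$ intervals on which $\phi$ is $C^2$ and $\mathcal X$ is $C^1$. On these intervals (7.1), (7.2), (3.1) and (3.3) give
$$\phi''\ge H_2,\qquad\|\mathcal X(x,\cdot)\|_{L^1(\Lambda)}\le C\ell,\qquad\|\partial_x\mathcal X(x,\cdot)\|_{L^1(\Lambda)}\le C\ell H_1,$$
where
$$H_1=(\ell R^\tau)^{1+\gamma}N^{o(1)},\qquad H_2=(NR^{-\tau})^{2+\gamma}N^{-o(1)}.$$

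Estimate trivially where $|\phi'|\le H_1$, and integrate by parts elsewhere. Since $\phi'$ is monotone on each interval, the boundary terms and the term containing $\phi''/\phi'^2$ contribute $O(\ell N/H_1)$. Also, $\{|\phi'|\le s\}$ has measure at most $CNs/H_2$. Therefore
$$\Big\|\int_{G_p\cap G_j}e^{i\lambda\phi}\mathcal X\,dx\Big\|_{L^1(\Lambda)}\le C\ell\Big(\int_{G_p\cap G_j}\min\Big(1,\frac{H_1}{|\phi'|}\Big)dx+\frac N{H_1}\Big)\le C\ell\Big(\frac{NH_1}{H_2}\log N+\frac N{H_1}\Big).$$

Sum over the at most $R^2$ pairs and divide by $N$. The result is at most
$$N^{o(1)}\big(R^{-\gamma+\tau(3+2\gamma)}+R^3N^{-\gamma}\big)\le N^{o(1)}\big(R^{-\gamma/2}+R^3N^{-\gamma}\big).$$
This proves (7.3) and Theorem B. ∎
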